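\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prob}[Thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[$L^p$ estimates on convex domains]{The Szeg\H{o} projection and the $\db$-equation in $L^p$ on arbitrary convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Szeg\H{o} projection of every bounded convex domain in $\C^n$ is bounded on $L^p$ for $p$ near $2$. No smoothness, strict convexity or finite type is assumed. The range must shrink with the dimension: for each $p\neq2$, boundedness fails on some smooth convex domain. We also solve $\db u=f$ for $(0,1)$-forms with $L^p$ estimates on every bounded convex domain when $1\le p<\frac{4n}{2n-1}$, and we show that this is impossible on a smooth convex domain when $n\ge4$ and $\frac{4(n-2)}{n-3}<p<\infty$.
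\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded convex domain, and let $\sigma$ be surface measure on $\partial\Omega$. After a translation and a dilation we may assume
\begin{equation}\label{kappa}
\{|z|<1\}\subset\Omega\subset\{|z|<\kappa\}.
\end{equation}
The Hardy space $H^p$ is the closure in $L^p(\partial\Omega)$ of the functions holomorphic near $\overline\Omega$. Given a weight with $\Lambda^{-1}\le\omega\le\Lambda$, the Szeg\H{o} projection $S_\omega$ is determined by two properties:
\begin{enumerate}
\item[(i)] $S_\omega f$ belongs to $H^2$;
\item[(ii)] $f-S_\omega f$ is orthogonal to $H^2$ in $L^2(\omega\,d\sigma)$.
\end{enumerate}
We write $S=S_1$. On the unit disc, for example, $S$ is the Riesz projection.

\begin{Prob}[The $L^p$ problem for the Szeg\H{o} projection]\label{prob}
Does every bounded convex domain admit some $p\ne2$ for which $S$ is bounded on $L^p(\partial\Omega)$? Is there a $p\neq 2$ that works for all such domains?
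\end{Prob}

Boundedness for $1<p<\infty$ was proved by Phong and Stein for smooth strongly pseudoconvex domains \cite{PS}, and by McNeal and Stein for smooth convex domains of finite type \cite{MS}. Lanzani and Stein reached strongly pseudoconvex domains of class $C^2$ \cite{LS17}, and they also treated nonsmooth planar domains \cite{LS04}. For a general convex domain with $n\geq2$, even a smooth one, we know of no earlier result for any $p\ne2$. One obstacle is that the usual substitute for $S$, the Cauchy--Leray integral, can be unbounded on a smooth convex domain \cite{LS19}.

A similar question arises for orthogonal polynomials and Krein systems with a rough weight. There, Alexis \cite{Alexis}, following Alexis, Aptekarev and Denisov \cite{AAD}, combines a membership relation and an orthogonality relation into one equation $(I-Q)X=Y$. The operator $Q$ is antisymmetric on $L^2$, so $I-Q$ is invertible however large $Q$ is, and interpolation extends this to $p$ near $2$. We apply this idea to (i) and (ii). It requires some projection onto $H^2$ that is already bounded on $L^p$. In \cite{Alexis} a Fourier projection plays that role. Here one has to be constructed.

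\begin{Thm}\label{main}
Let $\Omega\subset\C^n$ be a convex domain satisfying \eqref{kappa}.
\begin{enumerate}
\item[(a)] There is one linear operator $\Pi$ that is a bounded projection of $L^p(\partial\Omega)$ onto $H^p$ whenever $\left|\frac1p-\frac12\right|<\frac1{4n}$. Its norm is bounded in terms of $n,\kappa,p$.
\item[(b)] There is $\epsilon=\epsilon(n,\kappa,\Lambda)>0$ such that $S_\omega$ extends to a bounded projection of $L^p(\partial\Omega)$ onto $H^p$ whenever $\left|\frac1p-\frac12\right|<\epsilon$.
\end{enumerate}
\end{Thm}

\begin{Cor}
For $p$ as in Theorem \ref{main}(b), the pairing $\int F\overline G\,\omega\,d\sigma$ identifies $H^{p'}$ with the dual of $H^p$.
\end{Cor}
\begin{proof}
Represent a functional on $H^p$ by some $g\in L^{p'}$, and replace $g$ by $S_\omega g$. If $G\in H^{p'}$ annihilates $H^p$, then $G=S_\omega G$ annihilates $L^p$.
\end{proof}

So the first question in Problem \ref{prob} has a positive answer. The second has a negative one.

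\begin{Prop}\label{sharp}
For each $n>36$ there is a bounded convex domain in $\C^n$ with $C^\infty$ boundary on which $S$ is unbounded on $L^p$ for every $p\in(1,\infty)$ with $\left|\frac1p-\frac12\right|\ge\frac3{\sqrt n}$.
\end{Prop}

The weights used to construct $\Pi$ also apply to the $\db$-equation. Problem 6.3.2 of the list \cite{List} asks for $L^p$ estimates on smooth convex domains in $\C^n$. Polking obtained them for $n=2$ \cite{Polking}, and they hold in every dimension under a finite type hypothesis \cite{Fischer}. They can fail on smooth pseudoconvex domains \cite{FS}; see \cite{Du} for a recent negative result in the sup norm.

\begin{Thm}\label{dbar}\leavevmode
\begin{enumerate}
\item[(a)] Let $\Omega\subset\C^n$ be a bounded convex domain and $1\le p<\frac{4n}{2n-1}$. Every $\db$-closed $(0,1)$-form $f\in L^p(\Omega)$ equals $\db u$ for some $u$ with
\[
\|u\|_{L^p(\Omega)}\le C(n,p)\operatorname{diam}(\Omega)\,\|f\|_{L^p(\Omega)}.
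\]
For $p\ge2$ one may take the solution of minimal $L^2$ norm.
\item[(b)] For each $n\ge4$ there is a bounded convex domain in $\C^n$ with $C^\infty$ boundary such that, whenever $\frac{4(n-2)}{n-3}<p<\infty$, some $\db$-closed $(0,1)$-form in $L^p$ has no solution in $L^p$.
\end{enumerate}
\end{Thm}

Several ingredients come from elsewhere. Recovering $S$ from an oblique projection goes back to Kerzman and Stein \cite{KS}, and the stability of invertibility under interpolation to Shneiberg \cite{Sh}. Our weighted estimates are those of Berndtsson and Charpentier \cite{BC} and of Donnelly and Fefferman \cite{DF}. We pass from them to $L^p$ in the manner of Rubio de Francia \cite{RdF} and, for $p<2$, of Berndtsson and P\u{a}un \cite{BP}. The exponent $\frac{4n}{2n-1}$ appears in Chen's theorem on the integrability of the Bergman kernel with one variable fixed \cite{Chen}. The obstruction in Proposition \ref{sharp} is of the kind Barrett found on the worm domain \cite{Barrett}. Theorem \ref{dbar}(b) uses the Lie ball, whose Bergman projection is known to be irregular \cite{BB}.

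\subsection{Remaining questions}
We do not find the best exponents. Theorem \ref{dbar} leaves a gap between $\frac{4n}{2n-1}$ and $\frac{4(n-2)}{n-3}$, and it concerns only $(0,1)$-forms. We also do not know whether $\epsilon$ in Theorem \ref{main}(b) must depend on $\kappa$ when $\omega=1$.

\subsection{Organization}
Sections \ref{basics} and \ref{weighted} collect the geometry and the weighted estimates. Theorem \ref{main} is proved in Section \ref{szego}, Theorem \ref{dbar}(a) in Section \ref{solve}, and the negative results in Section \ref{faces}. Three lemmas stated in Section \ref{szego} are proved in Sections \ref{maxsec} and \ref{invsec} and in Appendix \ref{app}.

\subsection{Notation}
We write $p'$ for the dual exponent, $dV$ and $|E|$ for Lebesgue measure, and $A^p(D)$ for the holomorphic functions in $L^p(D)$. The relation $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. Constants may depend on $n$ and on the exponents. They also depend on $\kappa$ in Sections \ref{szego} and \ref{maxsec} and in the appendix, but not in Sections \ref{basics}, \ref{weighted} and \ref{solve}.

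For $\xi\in\partial\Omega$ and $0\le t<1$, put $\delta(t\xi)=1-t$. The function $\delta$ is concave and $1$-Lipschitz. Polar coordinates give $dV=t^{2n-1}dt\,d\sigma_0(\xi)$, where $\sigma\le\sigma_0\le\kappa\sigma$.

\section{Convex domain basics}\label{basics}

Let $\mathcal L$ be the set of complex affine functions $\ell$ with $\re\ell>0$ on $\Omega$, and let $\ell'$ be the linear part of $\ell$. For $a\in\Omega$ define the norm
\[
|v|_a=\sup_{\ell\in\mathcal L}\frac{|\ell'v|}{\re\ell(a)}.
\]
Then $|v|_a<1$ exactly when the disc $\{a+\lambda v:|\lambda|\le1\}$ lies in $\Omega$. Hence
\begin{equation}\label{eucl}
|v|/\operatorname{diam}\Omega\le|v|_a\le|v|/\delta(a).
\end{equation}
Let $a,z\in\Omega$ and $R=|z-a|_a$. Every $\ell\in\mathcal L$ satisfies $|\re\ell(z)-\re\ell(a)|\le R\re\ell(a)$, and $\delta=\inf\{\re\ell:\ell\in\mathcal L,\ \ell(0)=1\}$. Therefore
\begin{equation}\label{slow}
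(1-R)|v|_z\le|v|_a\le(1+R)|v|_z,\qquad|\delta(z)-\delta(a)|\le R\,\delta(a).
\end{equation}

Put $B(a,R)=\{z\in\C^n:|z-a|_a<R\}$ and $c=1/(20n)$. Choose a maximal set $\{a_i\}\subset\Omega$ for which the balls $B(a_i,c/10)$ are disjoint, and write
\[
B_i=B(a_i,c),\quad B_i^*=B(a_i,\tfrac12),\quad V_i=|B(a_i,1)|,\quad\delta_i=\delta(a_i),\quad\langle z\rangle_i=1+|z-a_i|_{a_i}.
\]
By \eqref{slow} and maximality, the balls $B(a_i,c/4)$ cover $\Omega$. By \eqref{slow} and a comparison of volumes, the $B_i^*$ have bounded overlap. A linear change of variables gives
\begin{equation}\label{tail}
\int_\Omega\langle z\rangle_i^{-N}dV\lesssim V_i\qquad(N>2n).
\end{equation}
For $z\in B_i$ the set $B(z,c)$ is balanced about $z$, lies in $B(a_i,3c)$ and has volume $\sim V_i$. So a holomorphic $F$ satisfies
\begin{equation}\label{mean}
\sup_{B_i}|F|^p\lesssim V_i^{-1}\int_{B(a_i,3c)}|F|^p\,dV .
\end{equation}

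The next lemma is a form of Frankel's normalization \cite{Frankel}.

\begin{Lem}\label{tau}
For each $i$ there are $\ell_1,\dots,\ell_n\in\mathcal L$ with $\ell_j(a_i)=1$ and
\[
\max_j|\ell_j'v|\le|v|_{a_i}\le\sum_j|\ell_j'v|.
\]
For $0<\gamma<1$ there is a function $\tau_i$, pluriharmonic near $\overline\Omega$, with $\tau_i\sim\langle z\rangle_i^\gamma$ on $\overline\Omega$.
\end{Lem}
\begin{proof}
The set $\{\ell\in\mathcal L:\ell(a_i)=1\}$ is compact. Choose $\ell_1,\dots,\ell_n$ in it to maximize $|\det(\ell_1',\dots,\ell_n')|$. By Cramer's rule, each $\ell$ in this set has $\ell'=\sum c_j\ell_j'$ with $|c_j|\le1$. This proves the inequalities.

The function $1+\ell_j(z)=2+\ell_j'(z-a_i)$ has real part at least $1$ on $\overline\Omega$. Its modulus is therefore $\sim1+|\ell'_j(z-a_i)|$, and $\re(1+\ell_j)^\gamma\sim|1+\ell_j|^\gamma$. Take $\tau_i=\sum_j\re(1+\ell_j)^\gamma$.
\end{proof}

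\noindent\textbf{Definition.} A real function $\chi$, smooth near $\overline\Omega$, is \emph{$\gamma$-admissible} if $i\partial\chi\wedge\db\chi\le\gamma\,i\partial\db\chi$ on $\Omega$. Equivalently, $e^{-\chi/\gamma}$ is plurisuperharmonic.

\begin{Lem}\label{weights}
Let $0<\theta<1$, let $I$ be a finite nonempty set of indices, and let $b_i>0$. There is a $\sqrt\theta$-admissible $\chi$ with
\[
e^{\chi(z)}\sim\max_{i\in I}b_i\langle z\rangle_i^{-\theta}.
\]
The constants depend only on $n$ and $\theta$.
\end{Lem}
\begin{proof}
Apply Lemma \ref{tau} with $\gamma=\sqrt\theta$. Choose $N$ with $(\#I)^{1/N}\le2$, and set $e^\chi=\big(\sum_{i\in I}b_i^N\tau_i^{-\gamma N}\big)^{1/N}$. The comparison follows. Moreover
\[
e^{-\chi/\gamma}=\Big(\sum_{i\in I}(b_i^{-1/\gamma}\tau_i)^{-\gamma N}\Big)^{-1/(\gamma N)}
\]
is a concave function of the positive pluriharmonic functions $\tau_i$. Hence it is plurisuperharmonic.
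\end{proof}

\section{Weighted $L^2$ estimates}\label{weighted}

Write $\|u\|_\varphi^2=\int|u|^2e^{-\varphi}dV$. For a $(0,1)$-form $f$ and a nonnegative $(1,1)$-form $\Theta$, let $|f|_\Theta^2$ be the least $H$ with $i\bar f\wedge f\le H\Theta$.

We use H\"ormander's theorem in the following form \cite{Hormander,Demailly}. Let $D$ be a bounded pseudoconvex domain, and let $\varphi$ be plurisubharmonic on $D$,  with $i\partial\db\varphi\ge\Theta$ for a continuous $\Theta\geq 0$. If $f\in L^2_{\rm loc}$ is closed, then $\db u=f$ has a solution with
\begin{equation}\label{horm}
\|u\|_\varphi\le\big\||f|_\Theta\big\|_\varphi,
\end{equation}
provided the right side is finite.

Let $P$ be the orthogonal projection of $L^2(\Omega,\delta\,dV)$ onto its holomorphic functions.

\begin{Lem}[cf.\ \cite{BC}]\label{BC}
If $\chi$ is $\gamma$-admissible and $\gamma<1$, then
\[
\int_\Omega|PG|^2e^\chi\delta\,dV\le\frac1{1-\gamma}\int_\Omega|G|^2e^\chi\delta\,dV.
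\]
\end{Lem}
\begin{proof}
The function $\varphi=\chi-\log\delta$ is plurisubharmonic. In $L^2(e^{-\varphi})$, the function $(G-PG)e^\chi$ is orthogonal to all holomorphic functions. So $Ge^\chi$ and $e^\chi PG$ have the same projection $F$ onto them. The difference $u=e^\chi PG-F$ is the minimal solution of $\db u=e^\chi PG\,\db\chi$. By \eqref{horm} with $\Theta=i\partial\db\chi$, we have $\|u\|_\varphi^2\le\gamma\|e^\chi PG\|_\varphi^2$. Hence
\[
\|e^\chi PG\|_\varphi^2=\|F\|_\varphi^2+\|u\|_\varphi^2\le\|e^\chi G\|_\varphi^2+\gamma\|e^\chi PG\|_\varphi^2.\qedhere
\]
\end{proof}

For a $(0,1)$-form $f$ put $|f(z)|_*=\sup\{|\sum f_j(z)\bar v_j|:|v|_z\le1\}$. By \eqref{eucl}, $|f|_*\lesssim\operatorname{diam}(\Omega)|f|$.

\begin{Lem}[cf.\ \cite{DF,BC}]\label{twist}
Let $0<\varepsilon<1$. There is a smooth positive form $\Theta_\varepsilon$ with $|f|_{\Theta_\varepsilon}\le C(n,\varepsilon)|f|_*$ for all $f$, and with the following property. Let $\varphi$ be continuous and plurisubharmonic, let $0\le\Theta_0\le i\partial\db\varphi$ with $\Theta_0$ continuous, and put $\Theta=\Theta_0+\Theta_\varepsilon$. Then every closed $f\in L^2_{\rm loc}$ with $\||f|_\Theta\|_\varphi<\infty$ has a solution with
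\[
\|u\|_\varphi\le(1-\varepsilon)^{-1}\big\||f|_\Theta\big\|_\varphi.
\]
\end{Lem}
\begin{proof}
We use the universal barrier of \cite{NN}. Let $\mathcal C$ be the cone of real affine functions that are positive on $\Omega$. It has dimension $d=2n+1$. Put
\[
\phi(z)=\log\int_{\mathcal C}e^{-L(z)}dL.
\]
Fix $z$, and give $\mathcal C$ the probability measure proportional to $e^{-L(z)}dL$. Then $L=sL_0$, where $L_0$ is uniform on the convex body $\{L\in\mathcal C:L(z)=1\}$, the factor $s$ is independent of $L_0$, $\E s=d$ and $\E s^2=d(d+1)$. Put $q(v)=\E(L_0'v)^2$. The real derivatives of $\phi$ satisfy
\[
(D\phi\,v)^2=(\E L'v)^2\le d^2q(v),\qquad D^2\phi(v,v)=\operatorname{Var}(L'v)\ge d\,q(v).
\]
The mean square of an affine function on a convex body is at least $c_n$ times its squared supremum. Thus $q(v)\gtrsim\sup(L_0'v)^2$. Adding these inequalities for $v$ and $iv$ gives
\[
i\partial\phi\wedge\db\phi\le d\,i\partial\db\phi,\qquad\sum\phi_{j\bar k}v_j\bar v_k\gtrsim|v|_z^2.
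\]

Set $\psi=2\varepsilon^2\phi/d$ and $\Theta_\varepsilon=2i\partial\db\psi$, so that $|\db\psi|_\Theta\le\varepsilon$. On a convex domain $D\Subset\Omega$, let $u$ be the solution that is minimal in $L^2(D,e^{-\varphi-\psi})$. Then $ue^\psi$ is orthogonal to the holomorphic functions in $L^2(D,e^{-\varphi-2\psi})$. So \eqref{horm} gives, on $D$,
\[
\|u\|_\varphi\le\big\||f+u\,\db\psi|_\Theta\big\|_\varphi\le\big\||f|_\Theta\big\|_\varphi+\varepsilon\|u\|_\varphi.
\]
Let $D$ increase to $\Omega$ and take a weak limit.
\end{proof}

\section{The Szeg\H{o} projection: proof of Theorem \ref{main}}\label{szego}

The plan is to move a boundary function into $\Omega$, apply $P$, and return to the boundary. The intermediate space is the mixed norm space $\X^p$, with
\[
\|G\|_{\X^p}^p=\int_{\partial\Omega}\Big(\int_0^1|G(t\xi)|^2(1-t)\,t^{2n-1}dt\Big)^{p/2}d\sigma_0(\xi).
\]
Thus $\X^2=L^2(\delta\,dV)$.

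Given $h\ge0$ on $\partial\Omega$, extend it to be constant on rays from $0$, and let $h_i$ be its average over $B_i$. For $0<\theta<1$ define
\[
M_\theta h(\xi)=\sup_{0<t<1}\ \sup_i\ h_i\langle t\xi\rangle_i^{-\theta},\qquad\xi\in\partial\Omega.
\]

\begin{Lem}\label{maximal}
If $2n/\theta<r<\infty$, then $\|M_\theta h\|_{L^r(\partial\Omega)}\lesssim\|h\|_{L^r(\partial\Omega)}$.
\end{Lem}

The proof is in Section \ref{maxsec}.

\begin{Prop}\label{mixed}
If $\left|\frac1p-\frac12\right|<\frac1{4n}$, then $P$ is bounded on $\X^p$.
\end{Prop}
\begin{proof}
Since $P$ is self-adjoint on $\X^2$, we may assume $p>2$. Then $r=(p/2)'>2n$, and we fix $\theta<1$ with $r\theta>2n$. Let $h\ge0$ have norm one in $L^r(\sigma_0)$, and let $I$ be a finite set of indices with $h_i>0$. Take $\chi$ from Lemma \ref{weights} with $b_i=h_i$.

On $B_i^*$ we have $e^\chi\gtrsim h_i$ and $\delta\sim\delta_i$. Using \eqref{mean}, the bounded overlap and Lemma \ref{BC},
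\[
\sum_{i\in I}\int_{B_i}|PG|^2h\delta\,dV\lesssim\sum_{i\in I}h_i\int_{B_i^*}|PG|^2\delta\,dV\lesssim\int_\Omega|PG|^2e^\chi\delta\,dV\lesssim\int_\Omega|G|^2e^\chi\delta\,dV.
\]
Also $e^{\chi(t\xi)}\lesssim M_\theta h(\xi)$. By H\"older's inequality and Lemma \ref{maximal}, the right side is $\lesssim\|G\|_{\X^p}^2$. Let $I$ increase, and take the supremum over $h$.
\end{proof}

For a unit vector $\eta$, let $\Omega_\eta=\{\lambda\in\C:\lambda\eta\in\Omega\}$. For $f$ on $\partial\Omega$ and holomorphic $G$ on $\Omega$, define
\[
\mathcal Df(\lambda\eta)=\frac d{d\lambda}\left(\frac\lambda{2\pi i}\int_{\partial\Omega_\eta}\frac{f(\mu\eta)}{\mu-\lambda}\,d\mu\right),\qquad\mathcal JG(z)=\int_0^1G(tz)\,dt.
\]
The value of $\mathcal Df$ depends only on the point $\lambda\eta$.

\begin{Lem}\label{square}
Let $1<p<\infty$. Then $\|\mathcal Df\|_{\X^p}\lesssim\|f\|_{L^p(\partial\Omega)}$. If $G\in\X^p$ is holomorphic, then $\mathcal JG$ has radial boundary values in $H^p$, of norm $\lesssim\|G\|_{\X^p}$.
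\end{Lem}

This is a one-variable fact, proved in Appendix \ref{app}. The last tool is the inversion step from \cite{Alexis,AAD}.

\begin{Lem}\label{inverse}
Let $0<\epsilon_0<\frac12$ and $K\ge1$. Suppose $Q^*=-Q$ on $L^2(\mu)$, and that $Q$ has norm at most $K$ on $L^p(\mu)$ for $\left|\frac1p-\frac12\right|\le\epsilon_0$. Then $I-Q$ is invertible on $L^2(\mu)$, and its inverse is bounded on $L^p(\mu)$ for
\[
\left|\tfrac1p-\tfrac12\right|<\epsilon_0\log_2(1+K^{-2}).
\]
\end{Lem}

The proof is in Section \ref{invsec}.

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Pi=\mathcal JP\mathcal D$. By Proposition \ref{mixed} and Lemma \ref{square}, $\Pi$ maps $L^p(\partial\Omega)$ boundedly into $H^p$ when $\left|\frac1p-\frac12\right|<\frac1{4n}$. If $F$ is holomorphic near $\overline\Omega$, Cauchy's formula gives $\mathcal DF=F+\sum z_j\partial_jF$. This function is fixed by $P$, and $\mathcal J$ maps it to $F$. So $\Pi$ is the identity on $H^p$, which proves (a).

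For (b), let $\Pi^*$ be the adjoint of $\Pi$ in $L^2(\omega\,d\sigma)$. Properties (i) and (ii) become
\[
\Pi S_\omega f=S_\omega f,\qquad\Pi^*(f-S_\omega f)=0.
\]
With $Q=\Pi-\Pi^*$, they combine into
\begin{equation}\label{key}
(I-Q)S_\omega f=\Pi^*f.
\end{equation}
The operator $Q$ is antisymmetric. By (a) and duality, $\Pi^*$ and $Q$ are bounded on $L^p(\omega\,d\sigma)$ for $\left|\frac1p-\frac12\right|\le\frac1{8n}$, with bounds depending on $n,\kappa,\Lambda$. Lemma \ref{inverse} and \eqref{key} show that $S_\omega=(I-Q)^{-1}\Pi^*$ is bounded on $L^p$ for $p$ near $2$. The identities $\Pi S_\omega=S_\omega$ and $S_\omega\Pi=\Pi$ extend to $L^p$ by density, so the range of $S_\omega$ is $H^p$.
\end{proof}

\section{Solving $\db$: proof of Theorem \ref{dbar}(a)}\label{solve}

We prove the stronger estimate
\begin{equation}\label{strong}
\|u\|_p\lesssim\big\||f|_*\big\|_p.
\end{equation}

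We start locally. With $\ell_j$ as in Lemma \ref{tau}, let $E_i$ be the ellipsoid $\sum_j|\ell_j'(z-a_i)|^2<\frac1{4n}$. Then $B(a_i,10c)\subset E_i\subset B_i^*$. An affine map takes $E_i$ to the unit ball and makes $|f|_*$ comparable to the Euclidean norm. On the ball, $\db$ is solvable with $L^p$ estimates for every $p\geq1$ \cite{Kerzman}. So there is $v_i$ with
\begin{equation}\label{local}
\db v_i=f\ \text{ on }E_i,\qquad\int_{E_i}|v_i|^p\,dV\lesssim\int_{B_i^*}|f|_*^p\,dV.
\end{equation}

\begin{proof}[Proof of \eqref{strong} for $1\le p<2$]
Take a partition of unity $\{\psi_i\}$ with $\psi_i\in C_c^\infty(B_i)$ and $|\db\psi_i|_*\lesssim1$. Put $v=\sum\psi_iv_i$. By \eqref{local}, $\|v\|_p\lesssim\||f|_*\|_p$. The form $g=f-\db v$ is closed, and on $B_i$ it equals $\sum_j(v_i-v_j)\db\psi_j$.

If $z\in B_i\cap B_j$, then $v_i-v_j$ is holomorphic on $B(z,c)\subset E_i\cap E_j$. The mean value inequality and \eqref{local} show that the numbers $b_i=\sup_{B_i}|g|_*$ satisfy
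\[
\sum_ib_i^pV_i\lesssim\big\||f|_*\big\|_p^p.
\]
We may assume $g\ne0$. Take $\tau_i$ from Lemma \ref{tau} with $\gamma=\frac12$, and put
\[
\Psi=\sum_ib_i^p\tau_i^{-(4n+2)}.
\]
Then $|g|_*^p\lesssim\Psi$, and $\int\Psi\,dV\lesssim\||f|_*\|_p^p$ by \eqref{tail}. Each nonzero term has a plurisubharmonic logarithm. In particular the terms are subharmonic, so convergence in $L^1$ implies local uniform convergence. Thus $\varphi=(\frac2p-1)\log\Psi$ is continuous and plurisubharmonic.

Lemma \ref{twist}, with $\Theta_0=0$ and $\varepsilon=\frac12$, gives $u_0$ with $\db u_0=g$ and
\[
\int|u_0|^2\Psi^{1-2/p}\,dV\lesssim\int|g|_*^2\Psi^{1-2/p}\,dV\lesssim\int\Psi\,dV.
\]
By H\"older's inequality,
\[
\int|u_0|^p\,dV\le\Big(\int|u_0|^2\Psi^{1-2/p}\,dV\Big)^{p/2}\Big(\int\Psi\,dV\Big)^{1-p/2}\lesssim\int\Psi\,dV.
\]
Take $u=v+u_0$.
\end{proof}

\begin{proof}[Proof of \eqref{strong} for $2\le p<\frac{4n}{2n-1}$]
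Let $u$ be the solution of minimal $L^2$ norm. Lemma \ref{twist} with $\varphi=0$ gives its existence and settles $p=2$. So assume $p>2$. Put $r=(p/2)'>2n$, and fix $\theta<1$ with $r\theta>2n$.

Let $\gamma=\sqrt\theta$, and let $\chi$ be $\gamma$-admissible. Then $ue^\chi$ is the minimal solution in $L^2(e^{-\chi})$ for the form $(f+u\,\db\chi)e^\chi$. Apply Lemma \ref{twist} with $\varphi=\chi$, $\Theta_0=i\partial\db\chi$ and $\varepsilon=(1-\sqrt\gamma)/2$:
\[
(1-\varepsilon)\|u\|_{-\chi}\le C\big\||f|_*\big\|_{-\chi}+\sqrt\gamma\,\|u\|_{-\chi}.
\]
Since $\chi$ is bounded, the last term is finite and can be absorbed. Hence
\begin{equation}\label{wu}
\int|u|^2e^\chi\,dV\lesssim\int|f|_*^2e^\chi\,dV.
\end{equation}

Let $u_i^2$ be the average of $|u|^2$ over $B_i^*$. Let $I$ be a finite set of indices with $u_i>0$, and put $\Sigma=\sum_{i\in I}u_i^pV_i$. Take $\chi$ from Lemma \ref{weights} with $b_i=u_i^{p-2}$. Since $(p-2)r=p$, estimate \eqref{tail} gives $\int e^{r\chi}\,dV\lesssim\Sigma$. By \eqref{wu} and H\"older's inequality,
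\[
\Sigma\lesssim\int|u|^2e^\chi\,dV\lesssim\big\||f|_*\big\|_p^2\,\Sigma^{1/r}.
\]
So $\Sigma\lesssim\||f|_*\|_p^p$, uniformly in $I$.

Finally, $u-v_i$ is holomorphic on $E_i$. By \eqref{mean} and \eqref{local},
\[
\int_{B_i}|u|^p\,dV\lesssim u_i^pV_i+\int_{B_i^*}|f|_*^p\,dV.
\]
Summing over $i$ proves \eqref{strong}.
\end{proof}

\section{Flat faces: proofs of Proposition \ref{sharp} and Theorem \ref{dbar}(b)}\label{faces}

Both examples place a nonsmooth convex domain inside the boundary of a smooth one. Let $D\subset\C^{n-1}$ be a bounded convex domain. Write $\overline D=\bigcap_{j\geq1}\{L_j\le0\}$, where the $L_j$ are real affine supporting functions with unit gradients. Let $\vartheta$ be a smooth convex function on $\R$ that vanishes exactly on $(-\infty,0]$ and whose derivatives of positive order are bounded. Then $\varrho=\sum2^{-j}\vartheta(L_j)$ is smooth and convex, and it vanishes exactly on $\overline D$. Hence
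\[
\Omega_D=\{(z,w)\in\C^{n-1}\times\C:|w|^2+\varrho(z)<1\}
\]
is a bounded convex domain with smooth boundary. Its boundary contains $D\times\{|w|=1\}$.

\begin{Lem}\label{face}
Let $2<p<\infty$.
\begin{enumerate}
\item[(a)] If the Szeg\H{o} projection of $\Omega_D$ is bounded on $L^p$, then there is $C$ such that, for all $F\in A^p(D)$,
\[
\|F\|_{L^p(D)}\le C\sup\Big\{\Big|\int_DF\overline G\,dV\Big|:G\in A^{p'}(D),\ \|G\|_{L^{p'}(D)}\le1\Big\}.
\]
\item[(b)] If every closed $(0,1)$-form in $L^p(\Omega_D)$ has a solution in $L^p$, then there is $C$ such that, for all $v\in C^\infty(\C^{n-1})$,
\[
\operatorname{dist}_{L^p(D)}(v,A^p(D))\le C\|\db v\|_{L^p(D)}.
\]
\end{enumerate}
\end{Lem}
\begin{proof}
(a) Polynomials are dense in $A^p(D)$, by dilation and polynomial approximation on convex sets. So let $F\ne0$ be a polynomial. Put $F_k=F(z)w^k$ and $g=|F_k|^{p-2}F_k/\|F_k\|_p^{p-1}$, with norms taken on $\partial\Omega_D$. Then
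\[
\|F_k\|_p=\langle F_k,g\rangle=\langle F_k,Sg\rangle,
\]
and $\|Sg\|_{p'}\le C$ by duality. Since $S$ commutes with rotations in $w$, we have $Sg=G_k(z)w^k$ on $D\times\{|w|=1\}$. Here $G_k$ is holomorphic and $\|G_k\|_{L^{p'}(D)}\le C$. Almost everywhere on the rest of the boundary $|w|<1$, so the $L^p$ norm of $F_k$ there tends to $0$ as $k\to\infty$. This proves (a).

(b) By the open mapping theorem, solutions exist with a uniform bound. Apply this to $w^k\db v$, and average the solution over rotations in $w$ against the $k$th character. We obtain a solution $w^k(v-H_k(z))$, with $H_k$ holomorphic, that obeys the same bound. Integrating in $w$,
\[
\int_D|v-H_k|^p\,dV\le C^p\int_{\{\varrho<1\}}|\db v|^p(1-\varrho)^{kp/2+1}\,dV.
\]
Let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Put $d=n-2$, $N=d+1$, $\beta=1/(2\sqrt d)$ and
\[
D=\{(\lambda,z')\in\C\times\C^d:|\lambda|<1,\ |\arg\lambda|<\beta,\ |z'|<\re\lambda\}.
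\]
The function $W(y)=\cos^{2d}y$ lies between $\frac34$ and $1$ for $|y|\le\beta$. Consequently $\int_0^\beta\cos(\alpha y)W(y)\,dy$ is positive at $\alpha=0$ and negative at $\alpha=3\pi/(2\beta)$. So there is $\alpha\in(0,3\pi\sqrt d)$ with
\begin{equation}\label{zero}
\int_{-\beta}^\beta e^{i\alpha y}W(y)\,dy=0.
\end{equation}
Define $p$ by $\alpha=4N(\frac12-\frac1p)$. Then $0<\frac12-\frac1p<\frac3{\sqrt n}<\frac12$. By duality and interpolation, it suffices to show that the conclusion of Lemma \ref{face}(a) fails for this $p$. Suppose it holds.

We test it on functions $F$ of $\lambda$ alone. By the mean value property in $z'$, we may replace $G$ by $G(\lambda,0)$. This leaves the measure $(\re\lambda)^{2d}dV(\lambda)$ on a sector. Put $\lambda=e^\zeta$ with $\zeta=x+iy$, and write $F=e^{-2N\zeta/p}\Phi$ and $G=e^{-2N\zeta/p'}\Psi$. On the half-strip $\{x<0,\ |y|<\beta\}$, the norms of $F$ and $G$ become comparable to $\|\Phi\|_p$ and $\|\Psi\|_{p'}$. The pairing becomes a constant multiple of $\iint\Phi\overline\Psi e^{i\alpha y}W\,dx\,dy$.

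Fix $\Phi_\varepsilon(\zeta)=e^{-\varepsilon^2\zeta^2}$ with $0<\varepsilon<1$, and use $\Phi=\Phi_\varepsilon(\cdot+T)$. Translate the resulting functions $\Psi$ by $T$, and take a weak limit as $T\to\infty$. We get $\Psi$ holomorphic on the full strip $|y|<\beta$, with $\|\Psi\|_{p'}\lesssim1$ and
\begin{equation}\label{lower}
\varepsilon^{-1/p}\lesssim\Big|\iint\Phi_\varepsilon\overline\Psi\,e^{i\alpha y}W\,dx\,dy\Big|.
\end{equation}
By the mean value inequality, $\Psi$ is bounded on narrower strips and $\|\Psi\|_{L^{p'}(\R)}\lesssim1$. A shift of contour gives
\[
\int_\R\Phi_\varepsilon(x+iy)\overline{\Psi(x+iy)}\,dx=\int_\R\Phi_\varepsilon(x+2iy)\overline{\Psi(x)}\,dx.
\]
By \eqref{zero}, we may subtract $\Phi_\varepsilon(x)$ from $\Phi_\varepsilon(x+2iy)$ without changing the double integral. So the right side of \eqref{lower} is
\[
\lesssim\sup_{|y|<\beta}\|\Phi_\varepsilon(\cdot+2iy)-\Phi_\varepsilon\|_{L^p(\R)}\lesssim\varepsilon^{1-1/p}.
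\]
This is a contradiction for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dbar}(b)]
Put $m=n-1\ge3$. Each $z\in\C^m$ can be written as $e^{is}(x+iy)$ with $x,y\in\R^m$ orthogonal and $a=|x|\ge b=|y|$. The quantity $a+b$ is the Lie norm of $z$, and we let $D$ be its unit ball. The polynomial $q(z)=\sum z_j^2$ satisfies $|q|=a^2-b^2$. Assume that the conclusion of Lemma \ref{face}(b) holds. We show that $p\le4(m-1)/(m-2)$.

Let $l$ be large. Let $\{Y_j\}$ be a real basis of the homogeneous harmonic polynomials of degree $l$ on $\R^m$, orthogonal and of equal norms on the unit sphere. Normalize it so that $\sum Y_j^2=1$ there. The addition theorem and Laplace's integral for Gegenbauer polynomials \cite{Muller} extend to $\C^m$ as polynomial identities. They give
\[
K_l(z):=\sum_j|Y_j(z)|^2=c_m\int_0^\pi(a^2+b^2+2ab\cos t)^l\sin^{m-3}t\,dt,
\]
where $c_m\int_0^\pi\sin^{m-3}t\,dt=1$. In particular $(a-b)^{2l}\le K_l\le(a+b)^{2l}$.

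Let $E=\{z\in D:a-b>1-1/l\}$. On $E$ we have $K_l\sim1$ and $\frac12<|q|<1$. The set $E$ contains a neighborhood of radius $\sim1/l$ of the $m$-dimensional manifold $\{a=1-1/(2l),\ b=0\}$. So $|E|\gtrsim l^{-m}$.

If $|q|\le\frac12$ and $0.9\le a+b<1$, then $4ab\ge\frac12$. The integral formula then gives $K_l\lesssim(a+b)^{2l}l^{-(m-2)/2}$. Where $a+b<0.9$, we have $K_l\le0.81^l$. Hence
\begin{equation}\label{small}
\int_{D\cap\{|q|\le1/2\}}K_l^{p/2}\,dV\lesssim l^{-1-p(m-2)/4}.
\end{equation}

Let $Y=\sum\pm Y_j$ with independent random signs. Put $v=\psi(|q|)\,Y/q$, where $\psi$ is smooth, equals $0$ on $[0,\frac14]$ and equals $1$ on $[\frac12,\infty)$. Then $\db v$ vanishes where $|q|>\frac12$, and $|\db v|\lesssim|Y|$ on $D$.

We claim that $\int_EH\bar v\,dV=0$ for all $H\in A^p(D)$. By density it suffices to treat homogeneous polynomials $H$. The set $E$ is invariant under $z\mapsto e^{is}z$, and $v=Y/q$ is homogeneous of degree $l-2$ on $E$. So only the degree $l-2$ matters. The set $E$ and the polynomial $q$ are also invariant under $SO(m)$. The function $Y/q$ belongs to the representation of $SO(m)$ on harmonics of degree $l$, and this representation does not occur among polynomials of degree $l-2$. The claim follows.

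The claim and our assumption give
\[
\int_E|v|^2\,dV\lesssim\|\db v\|_{L^p(D)}\|v\|_{L^{p'}(E)}.
\]
Take expectations. H\"older's inequality, Khintchine's inequality and \eqref{small} yield
\[
|E|\lesssim\big(l^{-1-p(m-2)/4}\big)^{1/p}|E|^{1/p'}.
\]
So $l^{-m}\lesssim l^{-1-p(m-2)/4}$. Letting $l\to\infty$ gives $p\le4(m-1)/(m-2)=4(n-2)/(n-3)$. Thus $\Omega_D$ is the required domain.
\end{proof}

\section{Proof of Lemma \ref{maximal}}\label{maxsec}

By monotone convergence we may restrict $i$ to a finite set. For $E\subset\C^n$, let $\pi E\subset\partial\Omega$ be the radial projection of $(E\cap\Omega)\setminus\{0\}$. Put $\mu_i=V_i/\delta_i$. We need three facts.

First, $\delta<2\delta_i$ on $B_i$ by \eqref{slow}. Jensen's inequality and polar coordinates give
\begin{equation}\label{m1}
h_i^r\mu_i\lesssim\int_{\pi B_i}h^r\,d\sigma.
\end{equation}

Second,
\begin{equation}\label{m2}
\sigma(\pi B(a_i,R))\lesssim R^{2n}\mu_i\qquad(R\ge1).
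\end{equation}
Indeed, if $t\xi\in B(a_i,R)\cap\Omega$, then $1-t\le2R\delta_i$ by \eqref{slow}. For $1-\delta_i/2<s<1$, estimate \eqref{eucl} gives $|s\xi-t\xi|_{a_i}\le2\kappa R$. So all these points $s\xi$ lie in $B(a_i,3\kappa R)$. They fill a set of volume $\gtrsim\delta_i\,\sigma(\pi B(a_i,R))$, which proves \eqref{m2}.

Third, there is $C=C(\kappa)$ such that
\begin{equation}\label{m3}
\pi B_i\cap\pi B_j\ne\emptyset,\quad\delta_j\le\delta_i,\quad R\ge1\quad\Longrightarrow\quad B(a_j,R)\subset B(a_i,CR).
\end{equation}
To see this, take $t\xi\in B_i$ and $z=t'\xi\in B_j$. Then $|t-t'|\le2\delta_i$, so $|z-a_i|_{a_i}\le1+2\kappa$ by \eqref{eucl}. Two applications of \eqref{slow} give $|v|_{a_i}\le(2+2\kappa)|v|_z\lesssim|v|_{a_j}$. The triangle inequality now yields \eqref{m3}.

Fix $\lambda>0$. If $M_\theta h(\xi)>\lambda$, then there are $k\ge0$ and $i$ with
\[
h_i>2^{k\theta}\lambda,\qquad\xi\in\pi B(a_i,2^{k+1}).
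\]
For each $k$, list the indices with $h_i>2^{k\theta}\lambda$ in order of decreasing $\delta_i$. Keep an index if $\pi B_i$ is disjoint from the projections already kept, and let $I_k$ be the set of kept indices. By \eqref{m3}, \eqref{m2} and \eqref{m1},
\[
\sigma\{M_\theta h>\lambda\}\lesssim\sum_{k\ge0}2^{2nk}\sum_{i\in I_k}\mu_i\lesssim\sum_{k\ge0}2^{(2n-r\theta)k}\lambda^{-r}\|h\|_r^r.
\]
So $M_\theta$ is of weak type $(r,r)$ for every $r>2n/\theta$. It is also sublinear and bounded on $L^\infty$. The Marcinkiewicz interpolation theorem completes the proof. \qed

\section{Inverting $I-Q$: proof of Lemma \ref{inverse}}\label{invsec}

In \cite{Alexis,AAD} the operator $Q$ is added in small increments, with an interpolation after each one. Our $Q$ does not depend on $p$, so one interpolation suffices. Put
\[
T=\frac{K^2+Q^2}{1+K^2},\qquad\text{so that}\qquad(I-Q)(I+Q)=(1+K^2)(I-T).
\]
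Since $Q$ is antisymmetric, $Q^2$ is self-adjoint and $-K^2\le Q^2\le0$. Hence $\|T\|_{L^2\to L^2}\le K^2/(1+K^2)$. When $\left|\frac1p-\frac12\right|=\epsilon_0$, we have $\|T\|_{L^p\to L^p}\le2K^2/(1+K^2)$. For $\left|\frac1p-\frac12\right|=s\epsilon_0$ with $0\le s\le1$, the Riesz--Thorin theorem gives
\[
\|T\|_{L^p\to L^p}\le\frac{2^sK^2}{1+K^2}.
\]
This is less than $1$ when $s<\log_2(1+K^{-2})$. For such $p$ the series
\[
(I-Q)^{-1}=\frac1{1+K^2}\,(I+Q)\sum_{j\ge0}T^j
\]
converges in operator norm on both $L^2$ and $L^p$. \qed

\appendix
\section{Square functions on slices: proof of Lemma \ref{square}}\label{app}

Let $\Delta\subset\C$ be a convex domain satisfying \eqref{kappa}. It is a Lipschitz domain with constants depending only on $\kappa$. For $\lambda\in\partial\Delta$ let
\[
\Gamma(\lambda)=\{z\in\Delta:|z-\lambda|<4\kappa\operatorname{dist}(z,\partial\Delta)\}.
\]
For $F$ holomorphic on $\Delta$ define
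\[
\mathcal NF(\lambda)=\sup_{\Gamma(\lambda)}|F|,\qquad\mathcal AF(\lambda)^2=\int_{\Gamma(\lambda)}|F'|^2\,dV,\qquad gF(\lambda)^2=\int_0^1|F'(t\lambda)|^2(1-t)t^{2n-1}dt.
\]
We quote two theorems, with norms in $L^p(\partial\Delta)$, $1<p<\infty$, and constants depending only on $p$ and $\kappa$.
\begin{itemize}
\item If $F$ is the Cauchy integral of $f$, then $\|\mathcal NF\|_p\lesssim\|f\|_p$ \cite{CMM}.
\item If $F(0)=0$, then $\|\mathcal NF\|_p\sim\|\mathcal AF\|_p$ \cite{Dahlberg}.
\end{itemize}

We check that $\|\mathcal AF\|_p\sim\|gF\|_p$. The mean value inequality on the discs of center $t\lambda$ and radius $(1-t)/2$ gives $gF\lesssim\mathcal AF$. For the converse, let $M$ be the Hardy--Littlewood maximal operator on $\partial\Delta$, and put $F_t'(\lambda)=F'(t\lambda)$. If $z\in\Gamma(\lambda)$ and $\delta(z)=s\le\frac14$, the mean value inequality gives
\[
|F'(z)|^2\lesssim\frac1s\int_{s/2}^{3s/2}\big(MF'_{1-u}(\lambda)\big)^2du.
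\]
The part of $\Gamma(\lambda)$ where $\delta=s$ has length $\lesssim s$. On $\{\delta\ge\frac14\}$, the maximum principle and the mean value inequality give $|F'|\lesssim\|gF\|_p$. Therefore
\[
\mathcal AF(\lambda)^2\lesssim\|gF\|_p^2+\int_{1/2}^1\big(MF'_t(\lambda)\big)^2(1-t)\,dt.
\]
The Fefferman--Stein vector-valued maximal inequality \cite{FeS} yields $\|\mathcal AF\|_p\lesssim\|gF\|_p$.

Now return to $\Omega$. For $h\ge0$ on $\partial\Omega$, polar coordinates give
\[
\int_{\partial\Omega}h\,d\sigma\sim\int_{|\eta|=1}\int_{\partial\Omega_\eta}h(\lambda\eta)\,|d\lambda|\,d\eta.
\]
Apply the planar estimates on $\Delta=\Omega_\eta$, with $F$ equal to $\lambda$ times the Cauchy integral of $f(\cdot\,\eta)$. Integrating over $\eta$ proves the bound for $\mathcal D$.

For $\mathcal J$, take $F(\lambda)=\lambda\,\mathcal JG(\lambda\eta)$. Then $F(0)=0$ and $F'(\lambda)=G(\lambda\eta)$. Integrating over $\eta$ gives
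\[
\Big\|\sup_{1/2<t<1}|\mathcal JG(t\,\cdot)|\Big\|_{L^p(\partial\Omega)}\lesssim\|G\|_{\X^p}.
\]
By Fatou's theorem on almost every slice, $\mathcal JG$ has radial limits almost everywhere. The dilates $\mathcal JG(t\,\cdot)$ are holomorphic near $\overline\Omega$, and they converge in $L^p(\partial\Omega)$ by dominated convergence. So the limit lies in $H^p$. \qed

\end{document}
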